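\documentclass{amsart}
\usepackage[OT2,T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{situation}[thm]{Situation}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\renewcommand{\O}{\mathcal O}
\renewcommand{\phi}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\w}{\mathfrak w}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sel}{Sel}
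\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\cores}{cores}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\disc}{disc}

\title[Zero-cycles on pencils with constant $2$-torsion]{Zero-cycles on pencils with constant $2$-torsion, without Schinzel's hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We remove Schinzel's hypothesis from Swinnerton-Dyer's method for zero-cycles of degree $1$ on pencils of $2$-coverings of abelian varieties with constant $2$-torsion. The number field and the fields of definition of the singular fibres are arbitrary. Assuming that Tate--Shafarevich groups are finite, we deduce Hasse principles for zero-cycles of degree $1$ on surfaces $y^2=f_1(x_1)f_2(x_2)$, with no hypothesis on their reduction, and on the varieties $y^2=cN(x)$, where $N$ is an incomplete norm form in four variables. The proof combines prime values of random polynomials, a count of pairs of quadratic forms, and the Chebotarev theorem in families.
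\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider a smooth, projective, geometrically integral variety $X$ over a number field $k$. Its index $I(X)$ is the greatest common divisor of the degrees of its closed points. The conjectures of Colliot-Th\'el\`ene--Sansuc and Kato--Saito (see \cite[\S15.1]{CTS21}) contain the following prediction.

\begin{conj}\label{conj}
A variety whose Brauer--Manin set $X(\mathbf A_k)^{\Br}$ is non-empty has index $1$.
\end{conj}

Suppose that $X$ is fibred over $\P^1_k$. To find an everywhere locally soluble fibre, one makes the polynomials defining the singular fibres take prime values, which in general requires Schinzel's hypothesis. Salberger \cite{Sal88} saw that for zero-cycles Dirichlet's theorem is enough, because one may use the fibre above a closed point of large degree. For rationally connected fibres, this idea led to the fibration theorem of Harpaz and Wittenberg \cite{HW16}.

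When the fibres are torsors under abelian varieties, one needs a locally soluble fibre whose Selmer group is also small. Swinnerton-Dyer \cite{SD95} showed how to find one. Colliot-Th\'el\`ene, Skorobogatov and Swinnerton-Dyer \cite{CTSSD98} turned this into a theorem on pencils of curves of genus $1$ whose Jacobians have rational $2$-torsion, later extended by Wittenberg \cite{Wit07}. Their theorem assumes an algebraic Condition (D), the finiteness of Tate--Shafarevich groups, and Schinzel's hypothesis.

The last assumption can be avoided for families of quadratic twists. This is how Colliot-Th\'el\`ene, Scavia and Skorobogatov \cite{CTSS26} treat Conjecture~\ref{conj} for surfaces $y^2=f_1(x_1)f_2(x_2)$. It can also be avoided, by the Green--Tao--Ziegler theorem, when all singular fibres lie above rational points \cite[Theorem 3.2]{CTS26}. For other pencils one would like to use Salberger's device, a possibility raised in \cite{Wit07}. The difficulty is that the Selmer group of a fibre depends on the units and the class group of its field of definition. In Salberger's device that field appears only after the primes have been chosen.

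We overcome this difficulty in the following setting.

\begin{situation}\label{sit}
Let $k$ be a number field and $A$ a principally polarized abelian variety of dimension $g\geq1$ over $k(t)$. Assume that $A[2]$ is constant, that is, comes from a $\Gamma_k$-module $M$. Let $\mc M$ be the set of closed points of $\P^1_k$ where $A$ has bad reduction. Assume that at each of them the reduction is semistable of toric rank $1$, with a group of components of order $2$.

Let $\w\in H^1(k(t),M)$, and let $Y$ be the associated torsor under $A$. Assume that $Y$ has a point over the strict henselization of $k(t)$ at every closed point of $\P^1_k$. Let $X\to\P^1_k$ be a smooth projective model of $Y$, and let $\Br_{\rm vert}$ be the group of elements of $\Br(X)$ that come from $\Br(k(t))$.
\end{situation}

Condition (D) is recalled in Definition~\ref{def:D}. It says that a certain geometric Selmer group is generated by $\w$ and the points of $A(k(t))$.

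\begin{thm}\label{t1}
In Situation~\ref{sit}, suppose that the polarization is given by a line bundle over $k(t)$. Suppose that Condition \textup{(D)} holds over an extension $k'/k$ of odd degree such that $\Gamma_{k'}$ acts on $M$ through a $2$-group. Assume that $\Sha(A_t)[2^\infty]$ is finite for the smooth fibres $A_t$ over extensions of $k$ of odd degree. If $X(\mathbf A_k)^{\Br_{\rm vert}}\neq\emptyset$, then $I(X)=1$.
\end{thm}

The method also applies to pencils of hyperelliptic curves. In the next two theorems \emph{we assume that $\Sha[2^\infty]$ is finite for Jacobians of hyperelliptic curves over number fields.} Condition (D) is verified in their proofs.

\begin{thm}\label{t2}
Let $f_1,f_2\in k[x]$ be separable, of even degrees $n_1,n_2\geq6$, neither of which is a power of $2$. Suppose that $f_1f_2$ has Galois group $S_{n_1}\times S_{n_2}$. Let $X$ be a smooth projective model of $y^2=f_1(x_1)f_2(x_2)$. If $X(\mathbf A_k)\neq\emptyset$, then $I(X)=1$.
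\end{thm}

\begin{thm}\label{t3}
Let $E/k$ be an extension of even degree $N\geq6$ whose normal closure has Galois group $S_N$. Let $V\subset E$ be any $k$-subspace of dimension at least $4$, and let $c\in k^\times$. Let $X$ be a smooth projective model of the double cover of $\P(V)$ given by $y^2=cN_{E/k}(x)$. If $X(\mathbf A_k)\neq\emptyset$, then $I(X)=1$.
\end{thm}

We add some remarks on these statements.

\begin{enumerate}
\item For $g=1$ and $M=\F_2^2$ one takes $k'=k$. Theorem~\ref{t1} then gives, without Schinzel's hypothesis, the zero-cycle version of the theorem of \cite{CTSSD98} quoted above. It covers K3 surfaces and elliptic surfaces with any number of singular fibres, defined over arbitrary extensions of $k$.
\item Our control of Selmer groups (Theorem~\ref{thm:selmer}) is unconditional.
\item The main theorem of \cite{CTSS26} requires, besides our Galois hypothesis, two primes at which $f_1$ and $f_2$ degenerate in a prescribed way. These primes serve to change the parity of Selmer ranks, which can be constant in a family of quadratic twists. We use the non-isotrivial pencil $x_2=tx_1$ instead, and need no such primes. On the other hand, \cite{CTSS26} allows degrees that are powers of $2$, for which our verification of (D) breaks down.
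\item For $\dim V=4$ and $N\geq10$, the threefolds of Theorem~\ref{t3} are of general type.
\item We remove neither Condition (D) nor the hypothesis on $A[2]$. In particular, we do not prove Conjecture~\ref{conj} for all pencils.
\end{enumerate}

The idea is to choose the field first and the primes afterwards. Let $\theta$ be a root of a random polynomial $f$ of large prime degree, and consider the fibres at $t=b-\theta$ with $b\in\O_k$. They are all defined over the same field $k(\theta)$. For most $f$, the class group of this field has very small $2$-rank. A few small auxiliary primes then suffice to cut down the Selmer group, and the resulting congruence on $b$ is mild enough for Schinzel's hypothesis to be proved on average over $f$.

The paper is organized as follows. Section~\ref{S2} describes the local conditions that define the Selmer groups. In Section~\ref{S3} we find prime values by a second moment argument, following Skorobogatov and Sofos \cite{SS23}. In Section~\ref{S4} we bound class groups, by a crude version over $k$ of the count of Ho, Shankar and Varma \cite{HSV18}, and we find small primes, by a theorem of Lemke Oliver and Smith \cite{LOS}. Section~\ref{S5} compares the Selmer groups of two fibres. Theorem~\ref{t1} is proved in Section~\ref{S6}, and Theorems~\ref{t2} and~\ref{t3} in Section~\ref{S7}.

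\subsubsection*{Notation}
We write $\Gamma_k$ for the absolute Galois group of $k$ and put $d=[k:\Q]$. We identify $\mu_2$ with $\F_2$. The Kummer map of an abelian variety is $\delta$, and $\partial$ is the residue map on $H^1(-,M)$ at a discrete valuation. If a quadratic character $\chi$ is unramified at $\mf p$, then $\chi(\mf p)\in\F_2$ is its value on Frobenius. The Weil pairing and the local Tate pairings are written $\ang{\ ,\ }$. In estimates, $c$ and $C$ are positive constants which may change from line to line.

\section{Preliminaries on pencils with constant $2$-torsion}\label{S2}

We work in Situation~\ref{sit}. Put $U=\P^1_k\setminus\mc M$. Let $L_P$ be the residue field of $P\in\mc M$, and put $L=\prod_PL_P$ and $D=[L:k]$. Let $\mc A\to\P^1_k$ be the N\'eron model of $A$.

\subsection{The geometric Selmer group}

Let $P\in\mc M$. Reduction embeds $M$ in the fibre $\mc A_P$, whose identity component has only $2^{2g-1}$ geometric points killed by $2$. Hence the map $\phi_P\colon M\to\F_2$ to the group of components is surjective.

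Over the strict henselization $F$ of $k(t)$ at $P$, the group $A(F)/2$ is the group of components. So its image in $H^1(F,M)=M$ is generated by a non-zero element $e_P\in M(L_P)$, and $\partial_P\delta(m)=\phi_P(m)e_P$ for $m\in M$. Thus a generator of inertia acts on $A[4]$ by $x\mapsto x+\phi_P(2x)e_P$. It preserves the Weil pairing, so $\phi_P(m)\ang{e_P,m'}=\phi_P(m')\ang{m,e_P}$ for all $m,m'$. Therefore $\phi_P=\ang{-,e_P}$.

A class $\xi\in H^1(k(t),M)$ dies in $H^1(F,A)$ if and only if $\partial_P\xi\in\F_2e_P$. In that case its torsor extends to a torsor under $\mc A$ near $P$, and the components of the special fibre define
\[
\psi_P(\xi)\in H^1(L_P,\F_2).
\]
The map $\psi_P$ is additive and vanishes on $\delta(A(k(t)))$. Moreover,
\begin{equation}\label{eq:psi}
\psi_P(\xi)=\ang{\xi(P),e_P}\qquad\text{if }\partial_P\xi=0.
\end{equation}

\begin{defin}[cf.~\cite{CTSSD98,Wit07}]\label{def:D}
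Let $\mc S(k)$ be the group of classes $\xi\in H^1(U,M)$ such that $\partial_P\xi\in\F_2e_P$ for all $P\in\mc M$. It contains $\w$. Put
\[
\mc D(k)=\{\xi\in\mc S(k):\ \psi_P(\xi)\in\F_2\psi_P(\w)\text{ for all }P\in\mc M\}.
\]
For a finite extension $K/k$, define $\mc D(K)$ in the same way after base change. \emph{Condition \textup{(D)}} holds over $K$ if $\mc D(K)=\F_2\w+\delta(A(K(t)))$.
\end{defin}

The $\phi_P$ and their conjugates form a map of $\Gamma_k$-modules $\phi\colon M\to\Phi=\F_2^{\mc M(\bar k)}$.

\begin{lemma}\label{lem:D}
\textup{(1)} If Condition \textup{(D)} holds over $k$, then $\phi$ is injective.

\textup{(2)} If $\phi$ is injective and $K/k$ has odd prime degree greater than $D$, then $\mc D(k)\to\mc D(K)$ is surjective.
\end{lemma}

\begin{proof}
(1) If $\ker\phi\neq0$, then $H^1(k,\ker\phi)$ has infinite image in $\mc D(k)$. But $A(k(t))$ is finitely generated.

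(2) The field $K$ is linearly disjoint from the splitting field of $\Phi$. In particular each $P$ remains a single point over $K$. Let $\xi\in\mc D(K)$. Since the degree is odd, $\cores\xi$ lies in $\mc D(k)$, and $\xi'=\xi-\res\cores\xi$ is killed by all residue maps and all $\psi_P$. So $\xi'$ lies in $H^1(K,M)$. By \eqref{eq:psi} and Shapiro's lemma it dies in $H^1(K,\Phi)$, so it comes from $H^0(K,\Phi/M)=H^0(k,\Phi/M)$. Thus $\xi'$ is a restriction from $k$. Its corestriction is zero, so $\xi'=0$.
\end{proof}

\subsection{The local conditions}\label{S2.2}

Suppose that $\infty\notin\mc M$. Let $\alpha_P\in L_P$ be the coordinate of $P$, and put $\alpha=(\alpha_P)\in L$. Define
\[
g_P=\cores_{L_P(t)/k(t)}\bigl((t-\alpha_P)\otimes e_P\bigr),\qquad
\mc V(K)=H^1(K,M)\oplus\bigoplus_{P\in\mc M}\F_2g_P
\]
for any field $K\supset k$. We write elements of $\mc V(K)$ as $\xi=\xi_0+\sum\e_P(\xi)g_P$. Their residue at infinity is $\partial_\infty\xi=\sum\e_P(\xi)N_{L_P/k}(e_P)\in M(k)$. The map $\psi_P$ is defined on $\mc V(K)$, with values in $H^1(K\otimes L_P,\F_2)$. A class unramified on $\A^1$ is constant, so $\mc S(k)$ is the kernel of $\partial_\infty$ on $\mc V(k)$.

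The torsor of $g_P$ extends to a torsor under $\mc A$ over $\A^1_k$. Call a finite set $S$ of places of $k$ \emph{large} if it contains the archimedean and $2$-adic places and everything spreads out over $\O_S$, in the following sense.
\begin{itemize}
\item The ring $\O_S[\alpha]$ is finite \'etale over $\O_S$.
\item The module $M$ and the classes $\w_0$ and $\psi_P(g_{P'})$ are unramified outside $S$.
\item The group $\mc A$ extends to a smooth group scheme over $\P^1_{\O_S}$. It is abelian away from the closure of $\mc M$, and along this closure it is an extension of $\F_2$ by a group scheme with connected fibres.
\item The map $M\to\mc A$ and the torsors of the $g_P$ extend over $\A^1_{\O_S}$.
\end{itemize}

Let $F$ be a finite extension of some $k_v$. For $t\in U(F)$, let $W(t)\subset H^1(F,M)$ be the image of $A_t(F)/2$. It is its own orthogonal complement, so its order does not depend on $t$. The implicit function theorem then shows that $W(t)$ is locally constant in $t$. If $v\notin S$ and the reduction of $t$ avoids that of $\mc M$, then $W(t)$ is the unramified subgroup $H^1_{\rm nr}$.

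\begin{lemma}\label{lem:local}
Let $S$ be large and $v\notin S$. Suppose that $\val(t-\alpha_P)=1$ for some $P$ and some embedding $L_P\subset F$. Then every $\eta\in W(t)$ has residue $r(\eta)e_P$ with $r(\eta)\in\F_2$. Let $\xi\in\mc V(F)$ have $\xi_0$ unramified, and view $\psi_P(\xi)$ in $H^1_{\rm nr}(F,\F_2)=\F_2$. Then $\xi(t)\in W(t)$ if and only if $\psi_P(\xi)=0$, and
\[
\ang{\xi(t),\eta}=\psi_P(\xi)\,r(\eta)\qquad\text{for all }\eta\in W(t).
\]
\end{lemma}

\begin{proof}
As $\xi$ varies, $\xi(t)$ runs through the group $W^+$ of classes with residue in $\F_2e_P$. This group has order $2|H^1_{\rm nr}|=2|W(t)|$.

Each $\xi$ defines a torsor under $\mc A$ over $\A^1_{\O_F}$. If $\psi_P(\xi)=0$, its pullback along $t$ is trivial, by Lang's theorem and Hensel's lemma. So evaluation at $t$ maps $\ker\psi_P$ into $W(t)$. The image has index at most $2$ in $W^+$, so it equals $W(t)$, and $\ker\psi_P$ is the full preimage of $W(t)$.

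It remains to prove the formula when $\psi_P(\xi)=1$. Then the kernel of $\ang{\xi(t),-}$ on $W(t)$ is $(W^+)^\perp$. It has index $2$ in $W(t)$ and lies in $H^1_{\rm nr}$. Since $\phi_P$ is surjective, $\psi_P$ does not vanish on $H^1_{\rm nr}$, so $W(t)\neq H^1_{\rm nr}$. Hence $(W^+)^\perp=\ker r$.
\end{proof}

\section{The fibration argument}\label{S3}

The following data are fixed until the end of the proof of Theorem~\ref{thm:selmer}. We may assume that $X$ is a torsor under $\mc A$ over $U$.

\begin{situation}\label{sit2}
In Situation~\ref{sit}, assume that $\Gamma_k$ acts on $M$ through a $2$-group and that $\phi$ is injective. Let $n>\max(2D,3)$ be a prime number. Let $S_0$ be a finite set of places containing the archimedean ones. Let $(x_v)\in X(\mathbf A_k)$ lie above $(t_v)$, with $t_v\in U(k_v)$ for $v\in S_0$. Assume that $(x_v)$ is orthogonal to $\Br_{\rm vert}$, or that all $\psi_P(\w)$ vanish.
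\end{situation}

\subsection{A family of polynomials}

Choose a point of $U(k)$ that lies in the same component of $U(k_v)$ as $t_v$ for every real $v$, and make it the point at infinity. For real $v$, move $x_v$ along a path so that $t_v$ exceeds all real points of $\mc M$. Perturb the other $x_v$ so that $t_v\in U\cap\A^1$.

Apply Harari's formal lemma \cite[\S13.4]{CTS21} to the Brauer classes $\cores_{L_P/k}(\psi_P(\w),t-\alpha_P)$. After changing finitely many $x_v$ with $v\notin S_0$, we get a large set $S\supset S_0$, containing the primes of norm at most $nD$, such that
\begin{equation}\label{eq:formal}
\sum_{v\in S}\operatorname{inv}_v\cores_{L_P/k}(\psi_P(\w),t_v-\alpha_P)=0\qquad(P\in\mc M).
\end{equation}
Multiplying $t$ by the square of an $S$-unit, we make $\alpha$ integral, and also $t_v$ for the finite $v\in S$.

Let $\mf m$ be a high power of the product of the primes in $S$. Let $v\mid\mf m$, let $f\equiv x^n$ have degree $n$, and let $b\equiv t_v$, both congruences being modulo $\mf m\O_v$. For a root $\theta$ of $f$, put $F=k_v(\theta)$ and $t=b-\theta$. There are only finitely many possible fields $F$. So we can choose $\mf m$ such that $t$ is always as close to $t_v$ as we wish, and
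\begin{equation}\label{eq:close}
W(t)=W(t_v)\subset H^1(F,M),\quad
\frac{t-\alpha}{t_v-\alpha}\in(F\otimes L)^{\times2},\quad
\frac{f(b-\alpha)}{t_v-\alpha}\in(k_v\otimes L)^{\times2}.
\end{equation}

Fix a prime $\mf p_0\notin S$. Fix a small closed ball $\Omega$ around $x^n-1$ in the space of polynomials $f=a_0x^n+\dots+a_n$ over $k\otimes\R$. For a large real number $H$, let $\mc F$ be the set of $f\in\O_k[x]\cap H\Omega$ such that
\begin{itemize}
\item $f\equiv x^n\bmod\mf m$;
\item $\val_{\mf p_0}(a_0)=1$, and $f\bmod\mf p_0$ is separable of degree $n-1$.
\end{itemize}
Then $|\mc F|\asymp H^{(n+1)d}$. The complex roots of $f\in\mc F$ are bounded, and bounded away from each other. \emph{Almost all} will mean all but $o(|\mc F|)$. Almost all $f\in\mc F$ are irreducible, and a positive proportion are primitive.

For irreducible $f$ we write $K=k[x]/(f)=k(\theta)$ and $K_P=K\otimes L_P$, which is a field. Let $\Sigma$ be the set of places of $K$ that lie above $S$ or are poles of $\theta$. The prime $\mf p_0$ is unramified in $K$. Above it, $\theta$ has one simple pole and is integral at the other places, of which there is at least one.

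We use the parameters
\[
z=(\log H)^{1/4},\qquad Z=\exp((\log H)^{1/5}),\qquad B=\exp((\log H)^{2/5}).
\]
Let $\mc B$ be the set of $b\in\O_k$ such that $b\equiv t_v\bmod\mf m\O_v$ for $v\mid\mf m$, and $|\sigma(b)-B|\leq B/2$ for every complex embedding $\sigma$. For $f\in\mc F$ and $b\in\mc B$, the relations \eqref{eq:close} also hold at the archimedean places.

\subsection{Prime values on average}

We use Kai's form of Mitsui's prime number theorem \cite[\S3.1]{Kai}. Let $E$ be a number field of degree $e$, let $\mf c$ and $\mf q$ be non-zero ideals, and let $x_0$ generate $\mf c/\mf q\mf c$. Let $\mc C\subset E\otimes\R$ be a convex open subset of the ball of radius $R\,(N\mf c)^{1/e}$, where $N\mf q\leq\exp(c\sqrt{\log R})$. Then the sum of $\log N(x\mf c^{-1})$, over those $x\in\mc C$ with $x\equiv x_0\bmod\mf q\mf c$ and $x\mf c^{-1}$ prime, is
\begin{equation}\label{eq:kai}
\frac{\kappa_E}{N\mf c\,|(\O_E/\mf q)^\times|}\int_{\mc C}\bigl(1\pm N(x\mf c^{-1})^{\beta-1}\bigr)dx+O\bigl(R^e\exp(-c\sqrt{\log R})\bigr).
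\end{equation}
The constants depend only on $E$. The term involving $\beta$, whose sign may depend on $x$, occurs only if a real Hecke character modulo $\mf q$ has an exceptional zero $\beta$.

We dispose of that term by choosing $H$. Let $\beta(Q)$ be the largest real zero of the zeta functions of the extensions of the $L_P$ of degree at most $2$ and conductor of norm at most $Q$. Any two such zeros are zeros of the zeta function of a Galois number field of discriminant $Q^{O(1)}$. By \cite[Lemma 3]{Sta74}, the interval $[1-c/\log Q,1)$ therefore contains at most one of them. If $\beta(Q)$ lies in it, define $Q'\geq Q$ by $\beta(Q)=1-c/\log Q'$; then $\beta(Q')=\beta(Q)$. So $\beta(Q)\leq1-c/\log Q$ for arbitrarily large $Q$. \emph{From now on $H$ tends to infinity through values for which this holds with $Q=\exp\sqrt{\log H}$.}

\begin{prop}\label{prop:schinzel}
Let $\mf n\subset\O_k$ have norm at most $\exp((\log H)^{1/3})$, and be divisible by $\mf m\mf p_0^2$ and by all primes of norm at most $z$. Let $f_0\in\mc F$ and $b_0\in\mc B$ satisfy $\val_{\mf q}f_0(b_0-\alpha)<\val_{\mf q}\mf n$ for all primes $\mf q\mid\mf n$ of $L$. Let $\mf c$ be the part of the ideal $(f_0(b_0-\alpha))$ supported on these primes.

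Then, for all but a proportion $O(1/z)$ of the $f\in\mc F$ with $f\equiv f_0\bmod\mf n$, there is $b\in\mc B$ with $b\equiv b_0\bmod\mf n$ such that every component of $f(b-\alpha)\mf c^{-1}$ is a prime ideal not dividing $\mf n$. The implied constant is independent of $\mf n$, $f_0$ and $b_0$.
\end{prop}

\begin{proof}
In this proof $f$, $b$ and $b'$ satisfy the stated congruences, so $f(b-\alpha)\mf c^{-1}$ is integral and prime to $\mf n$. For $x\in\mf c$, let $\nu(x)$ be the product of the logarithms of the norms of the components of $x\mf c^{-1}$ if they are all prime, and $0$ otherwise. Put $\nu_b=\nu(f(b-\alpha))$, and write $\mathbb E$ for the mean over $f$. Let
\[
\rho(u)=\prod_{\alpha',\alpha''\in\mc M(\bar k)}(u-\alpha'+\alpha'')\in\O_k[u].
\]

Suppose that $\rho(b-b')\neq0$, and put $\gamma=(b-\alpha,b'-\alpha)\in L^2$. Fix all coefficients of $f$ except the last $2D$. Then $f\mapsto f(\gamma)$ is a bijection onto the intersection of $f_0(\gamma)+\mf n\O_k[\gamma]$ with a convex subset of a ball of radius $HB^C$. The lattice $\mf n\O_k[\gamma]$ has index $q\leq B^C$ in $\mf c\times\mf c$.

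Split the coset into classes modulo $q(\mf c\times\mf c)$, and the convex set into cubes of side $H\exp(-c'\sqrt{\log H})$ with $c'$ small. The cubes meeting the boundary contribute negligibly, as do the classes with a component that is not a generator. On the others, apply \eqref{eq:kai} in each factor of $L^2$. Powers of $B$ are absorbed by the error term, and so is the term involving $\beta$, by the choice of $H$. Summing over the fixed coefficients, we find
\[
\mathbb E(\nu_b\nu_{b'})=\kappa^2\prod_{\mf p}\sigma_{\mf p}+O\bigl(\exp(-c\sqrt{\log H})\bigr).
\]
Here $\kappa>0$ depends only on $L$, and $\sigma_{\mf p}$ is the $\mf p$-adic probability that $f(\gamma)\mf c^{-1}$ is prime to $\mf p$, divided by $\prod_{\mf q\mid\mf p}(1-1/N\mf q)^2$. The same argument with one factor $L$ gives
\[
\mathbb E(\nu_b)=\mu+O\bigl(\exp(-c\sqrt{\log H})\bigr),\qquad
\mu=\kappa\prod_{\mf q\mid\mf n}(1-1/N\mf q)^{-1}.
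\]

If $\mf p\nmid\mf n\rho(b-b')$, then $\gamma$ generates the maximal order at $\mf p$, so $\sigma_{\mf p}=1$. For every $\mf p\nmid\mf n$ we have $\sigma_{\mf p}\leq\exp(C/N\mf p)$. Hence $\kappa^2\prod\sigma_{\mf p}\leq\mu^2\exp(Cs)$, where $s$ is the sum of $1/N\mf p$ over the primes $\mf p\nmid\mf n$ dividing $\rho(b-b')$.

There are $O(\log B)=O(z^{8/5})$ such primes, all of norm greater than $z$. Those of norm greater than $z^3$ contribute $O(1/z)$ to $s$. The others contribute $O(1)$, so $\exp(Cs)=1+O(s)$. Each prime $\mf p\nmid\mf n$ of norm at most $z^3$ divides $\rho(b-b')$ for a proportion $O(1/N\mf p)$ of the pairs $(b,b')$. So the mean of $s$ is $O(1/z)$.

There are at least $B^{1/2}$ values of $b$, and for each of them $\rho(b-b')=0$ has $O(1)$ solutions. These pairs are negligible, because $\nu_b\ll(\log H)^D$. Thus the average $\bar\nu$ of $\nu_b$ over $b$ satisfies $\mathbb E((\bar\nu-\mu)^2)\ll\mu^2/z$. So $\bar\nu=0$ for a proportion $O(1/z)$ of the $f$.
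\end{proof}

\section{Class groups and small primes}\label{S4}

\subsection{Pairs of quadratic forms}

Let $\mc V_\Sigma\subset\mc V(K)$ be the group of $\xi$ such that $\xi_0$ is unramified outside $\Sigma$. To bound it we pass from square classes to pairs of quadratic forms, as in \cite{Woo14,BGW17,HSV18}. We can afford to lose powers of $\log H$, which makes the count short.

\begin{prop}\label{prop:class}
For almost all $f\in\mc F$ we have $\dim\mc V_\Sigma\leq(\log\log H)^2$.
\end{prop}

\begin{proof}
For irreducible $f$, let $\mc U(f)\subset K^\times/K^{\times2}$ consist of the classes that have even valuation at every finite place and are squares at the places dividing $a_0\disc(f)$. The module $M$ is a successive extension of copies of $\F_2$. Hence
\[
\dim\mc V_\Sigma\ll1+\omega(f)+\dim\mc U(f),
\]
where $\omega(f)$ is the number of primes dividing $a_0\disc(f)$. The mean of $\omega(f)$ is $O(\log\log H)$: a prime $\mf p$ of norm at most $H^{1/2}$ occurs for a proportion $O(1/N\mf p)$ of the $f$, and only $O(1)$ larger primes occur for each $f$. It is therefore enough to prove that
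\begin{equation}\label{eq:count}
\sum_f|\mc U(f)|\ll H^{(n+1)d}(\log H)^n.
\end{equation}

\emph{Step 1: a lattice.} Write $n=2m+1$. Put $\lambda(x)=\operatorname{Tr}_{K/k}(x/f'(\theta))$ and $\zeta_j=a_0\theta^j+\dots+a_j$. By Euler's formula, $\zeta_{n-1},\dots,\zeta_0$ is the basis dual to $1,\dots,\theta^{n-1}$ for the form $\lambda(xx')$. Let $I_1$ be the $\O_k$-module with basis
\[
1,\theta,\dots,\theta^{m-1},\zeta_m,\dots,\zeta_{n-1}.
\]
Since $\theta\zeta_{n-1}=-a_n$, both $I_1$ and $\theta I_1$ lie in $\O_k+\dots+\O_k\theta^{n-1}$. Also $\lambda(\theta^i)=0$ for $0\leq i\leq n-2$. Hence the forms $\lambda(xx')$ and $\lambda(\theta xx')$ are integral on $I_1$. The first has determinant $\pm a_0^{2(m+1)-n}=\pm a_0$.

Let $u\in K^\times$ represent a class in $\mc U(f)$. For each prime $\mf p$ choose $\gamma_{\mf p}\in K\otimes k_{\mf p}$ such that $u\gamma_{\mf p}^{-2}$ is a unit, equal to $1$ if $\mf p\mid a_0\disc(f)$. At the other primes $I_1$ is the maximal order and $f'(\theta)$ is a unit. So the local lattices $\gamma_{\mf p}^{-1}I_{1,\mf p}$ define a lattice $I\subset K$ on which
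\[
G_0(x,x')=\lambda(uxx'),\qquad G_1(x,x')=\lambda(u\theta xx')
\]
are integral. Every Gram determinant of $G_0$ on $n$ vectors of $I$ is divisible by $a_0$.

\emph{Step 2: short bases.} Put $\|x\|=H^{-1/2}\max_\sigma|\sigma(ux^2)|^{1/2}$, where $\sigma$ runs through the complex embeddings of $K$. All conjugates of $G_0(x,x')$ and $G_1(x,x')$ are $O(\|x\|\,\|x'\|)$. The covolume of $I$ is $\asymp H^{(m+1)d}|Nu|^{-1/2}$, and the unit ball has volume $\asymp H^{nd/2}|Nu|^{-1/2}$. By Minkowski's second theorem there are $k$-linearly independent $x_1,\dots,x_n\in I$ whose norms $\mu_1\leq\dots\leq\mu_n$ satisfy $\prod\mu_i^2\ll H$.

The Gram matrices in this basis satisfy $\det(xG_0-G_1)=hf(x)$, where $h=\det(G_0)/a_0$ is a non-zero integer with bounded conjugates. So $h$ lies in a fixed finite set, and $\prod\mu_i^2\asymp H$. Since $a_0^{2m}ux_1^2$ is integral, $\mu_1\gg H^{-C}$. Thus $(\mu_i)$ lies in one of $O((\log H)^n)$ dyadic boxes, which we now fix.

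We claim that
\begin{equation}\label{eq:cusp}
\mu_j\mu_{n-j}\gg1\qquad(1\leq j\leq n-1).
\end{equation}
Otherwise, by integrality, $x_1,\dots,x_j$ are orthogonal to $x_1,\dots,x_{n-j}$ for both forms. The span of $x_1,\dots,x_j$ is then the $G_0$-orthogonal of $x_1,\dots,x_{n-j}$, and it is stable under $\theta$. This is impossible because $K$ is a field.

\emph{Step 3: the count.} The number of pairs of integral symmetric matrices whose $(i,j)$ entries have all conjugates $O(\mu_i\mu_j)$ is
\[
\ll\prod_{i\leq j}\max(1,\mu_i\mu_j)^{2d}\asymp H^{(n+1)d}\prod_{i\leq j}\epsilon_{ij}^{2d},\qquad
\epsilon_{ij}=\max\bigl(1,(\mu_i\mu_j)^{-1}\bigr).
\]
By \eqref{eq:cusp}, we have $\epsilon_{ij}\ll1$ if $i+j\geq n$, and $\epsilon_{ij}\ll\mu_{n-j}/\mu_i$ otherwise. Therefore
\[
\prod_{i\leq j}\epsilon_{ij}^2=\prod_{i,j}\epsilon_{ij}\prod_i\epsilon_{ii}
\ll\prod_{i<j\leq n-1}\frac{\mu_j}{\mu_i}\ \prod_i\frac{\mu_n}{\mu_i}
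=\prod_{i<j}\frac{\mu_j}{\mu_i}=:\Theta .
\]
So there are $O(H^{(n+1)d}\Theta^d)$ such pairs.

A pair of Gram matrices determines $f$ up to $O(1)$ possibilities. Given $f$, suppose that two choices of $u$ and of a basis give the same pair. The linear map matching the bases commutes with $\theta$, so it is multiplication by an element of $K^\times$. Hence the two values of $u$ differ by a square. If the bases have the same first vector, they are equal.

Finally, we may replace each $x_j$ by $x_j+\sum_{i<j}c_{ij}x_i$, where $c_{ij}\in\O_k$ has all conjugates at most $\mu_j/\mu_i$ in absolute value. In this way each $f$ and each class in $\mc U(f)$ give $\gg\Theta^d$ distinct pairs of the size above. This proves \eqref{eq:count}.
\end{proof}

\subsection{A Chebotarev estimate}

We need the following consequence of \cite[\S1.2]{LOS}. Fix a number field $E$, an integer $e$ and $\epsilon>0$. Among the non-trivial Galois extensions of $E$ of degree at most $e$ and absolute discriminant at most $\Delta$, all but $O(\Delta^\epsilon)$ have the following property: every faithful irreducible character $\rho$ of the Galois group satisfies
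\begin{equation}\label{eq:los}
\sum_{N\mf q\leq R}\rho(\mathrm{Frob}_{\mf q})\ll R\exp(-c\sqrt{\log R})\qquad\text{for }R\geq(\log\Delta)^C.
\end{equation}
The constants depend on $E$, $e$ and $\epsilon$. Ramified primes are omitted from such sums.

\begin{lemma}\label{lem:cheb}
For almost all $f\in\mc F$ the following holds. Let $\chi\in H^1(K_P,\F_2)$ be unramified outside $\Sigma$. Then
\[
\sum_{N\mf Q\leq Z}(-1)^{\chi(\mf Q)}=\sum_{N\mf q\leq Z}(-1)^{\chi_0(\mf q)}+O\bigl(Z\exp(-c\sqrt{\log Z})\bigr)
\]
if $\chi$ is the restriction of some $\chi_0\in H^1(L_P,\F_2)$. Otherwise the same estimate holds without the sum on the right.
\end{lemma}

\begin{proof}
Up to $O(\sqrt Z+\log H)$, the left side is the sum over the primes of $L_P$ of the character induced from $(-1)^\chi$. Let $\rho$ be an irreducible constituent, and let $E_\rho$ be the fixed field of its kernel. As $n$ is prime, $\ker\rho$ acts on the roots of $f$ either transitively or trivially.

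In the first case the invariants of $\ker\rho$ in the induced representation form a line, and $\Gamma_{L_P}=\Gamma_{K_P}\ker\rho$. So $\rho$ is the character $(-1)^{\chi_0}$, and it occurs once.

In the second case $K$ embeds in $E_\rho$, which has bounded degree and discriminant at most $H^C$. So \eqref{eq:los} applies with $R=Z$, unless $K$ belongs to a list of $O(H)$ fields. The height of $\theta$ relative to $K$ is $O(H^d)$. A number field has $O(R^2)$ elements of relative height at most $R$, with a constant depending only on its degree \cite{Sch93}. Since $\theta$ and $a_0$ determine $f$, we have excluded $O(H^{3d+1})=o(|\mc F|)$ polynomials.
\end{proof}

\section{Variation of the Selmer group}\label{S5}

In this section $f\in\mc F$ is fixed, primitive and irreducible. The comparison of Selmer groups by reciprocity goes back to \cite{SD95,CTSSD98}; see also \cite{MR10}.

\begin{defin}
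Let $T=(T_P)$, where $T_P$ is a finite set of primes of $K_P$ not above $\Sigma$. An element $t=b-\theta$ with $b\in\mc B$ is \emph{$T$-admissible} if the following holds for every $P$. The zeros of $t-\alpha_P$ in $K_P$ outside $S$ are simple, have degree $1$ over $L_P$, and consist of $T_P$ and one further prime $\mf P_P(t)$.
\end{defin}

Since $f$ is primitive, Gauss's lemma shows that the norm to $L_P$ of the divisor of zeros of $t-\alpha_P$ is the ideal $(f(b-\alpha_P))$. This is how Proposition~\ref{prop:schinzel} produces admissible elements. Since $\O_S[\alpha]$ is \'etale, all these zeros, for all $P$, lie above distinct places of $K$, with the same completions. Lemma~\ref{lem:local} applies at these places. At every other place outside $S$ we have $W(t)=H^1_{\rm nr}$.

Suppose that $t$ is $\emptyset$-admissible, and put
\[
V=\{\xi\in\mc V_\Sigma:\ \xi(t)\in\Sel^2(A_t)\}.
\]

\begin{lemma}\label{lem:V}
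\textup{(1)} We have $\w\in V$.

\textup{(2)} If $\xi\in V$ and $\psi_P(\xi)$ is the restriction of $\chi_0\in H^1(L_P,\F_2)$, then $\chi_0$ is unramified outside $S$ and $\phi_P(\partial_\infty\xi)=0$.

\textup{(3)} If $\xi\in V$ and $\psi_P(\xi)\in\F_2\psi_P(\w)$ for all $P$, then $\xi\in\mc D(k)$.
\end{lemma}

\begin{proof}
At a pole $u\in\Sigma$ of $\theta$, the class $\xi(t)$ is unramified if and only if
\begin{equation}\label{eq:pole}
\partial_u\xi_0=\val_u(\theta)\,\partial_\infty\xi .
\end{equation}

(1) The local conditions hold above $S$ by \eqref{eq:close}, and at the poles by \eqref{eq:pole}. Apply reciprocity in $L_P$ to $(\psi_P(\w),f(b-\alpha_P))$. By \eqref{eq:formal} and \eqref{eq:close}, the places above $S$ contribute $0$. So $\psi_P(\w)$ vanishes at the prime below $\mf P_P(t)$, and we conclude by Lemma~\ref{lem:local}.

(2) By \eqref{eq:psi} and \eqref{eq:pole}, the residue of $\psi_P(\xi)$ above a place $u$ of $K$ outside $S$ is $\min(0,\val_u\theta)\,\phi_P(\partial_\infty\xi)$. The restriction of $\chi_0$ has the same residue at all places above a given prime of $L_P$ dividing $\mf p_0$. One of these places is a simple pole of $\theta$, and another is not a pole. Hence $\phi_P(\partial_\infty\xi)=0$. So $\psi_P(\xi)$ is unramified outside $S$, and so is its corestriction $\chi_0$.

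(3) By (2) and the injectivity of $\phi$, we have $\partial_\infty\xi=0$. So $\xi\in\mc D(K)$, and Lemma~\ref{lem:D} applies.
\end{proof}

For $\mf Q\in T_P$ and $\xi\in\mc V_\Sigma$, put $\lambda_{\mf Q}(\xi)=\psi_P(\xi)(\mf Q)$.

\begin{prop}\label{prop:compare}
Let $t'$ be $T$-admissible. If the linear forms $\lambda_{\mf Q}$, for $\mf Q\in\bigsqcup T_P$, are linearly independent on $V$, then
\[
\Sel^2(A_{t'})=\{\xi(t'):\ \xi\in V,\ \lambda_{\mf Q}(\xi)=0\text{ for all }\mf Q\}.
\]
\end{prop}

\begin{proof}
The element $(t'-\alpha_P)/(t-\alpha_P)$ is a square at every place of $K_P$ above $\Sigma$. This follows from \eqref{eq:close} above $S$, and at a pole of $\theta$ the element reduces to $1$. Hence for $\xi\in\mc V_\Sigma$ the local conditions on $\xi(t)$ and on $\xi(t')$ at $\Sigma$ are the same. Moreover, reciprocity in $K_P$ gives
\begin{equation}\label{eq:recip}
\psi_P(\xi)(\mf P_P(t'))=\psi_P(\xi)(\mf P_P(t))+\sum_{\mf Q\in T_P}\lambda_{\mf Q}(\xi).
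\end{equation}
By Lemma~\ref{lem:local}, an element $\xi\in\mc V_\Sigma$ therefore satisfies $\xi(t')\in\Sel^2(A_{t'})$ if and only if $\xi\in V$ and all $\lambda_{\mf Q}(\xi)$ vanish.

It remains to show that every Selmer class comes from $\mc V_\Sigma$. Its residue at $\mf P_P(t')$ is $\e_Pe_P$ for some $\e_P\in\F_2$. So it equals $\eta(t')$, where $\eta=\eta_0+\sum\e_Pg_P$ and $\eta_0$ is unramified outside $\Sigma$ and the places below $T$. At the place below $\mf Q\in T_P$, the residue of $\eta_0$ is $r_{\mf Q}e_P$ for some $r_{\mf Q}\in\F_2$.

Let $\xi\in V$. The sum over all places of the local pairings of $\xi(t')$ and $\eta(t')$ is zero. Only the zeros of the $t'-\alpha_P$ outside $S$ can contribute. By Lemma~\ref{lem:local} and \eqref{eq:recip},
\[
0=\sum_P\Bigl(\sum_{\mf Q\in T_P}\lambda_{\mf Q}(\xi)(r_{\mf Q}+\e_P)+\e_P\,\psi_P(\xi)(\mf P_P(t'))\Bigr)=\sum_{\mf Q}r_{\mf Q}\lambda_{\mf Q}(\xi).
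\]
Linear independence gives $r_{\mf Q}=0$ for all $\mf Q$, so $\eta\in\mc V_\Sigma$.
\end{proof}

\section{Proof of Theorem~\ref{t1}}\label{S6}

\begin{thm}\label{thm:selmer}
In Situation~\ref{sit2}, there are an extension $K/k$ of degree $n$ and a point $t\in U(K)$ such that
\[
\w(t)\in\Sel^2(A_t)\subset\{\xi(t):\ \xi\in\mc D(k)\}.
\]
At every place above a finite $v\in S_0$, the point $t$ can be taken arbitrarily close to $t_v$. At every real place above $v$, it lies in the component of $t_v$ in $U(k_v)$.
\end{thm}

\begin{proof}
The auxiliary primes will depend on $f$, whereas Proposition~\ref{prop:schinzel} concerns a fixed modulus. We reconcile the two by counting in two ways.

\emph{Step 1: labels.} Number the points of $\mc M$ as $P_1,\dots,P_s$. Let $\Pi_j$ be the set of primes $\mf q$ of $L_{P_j}$ of absolute degree $1$ such that $z<N\mf q\leq Z$ and $\psi_{P_j}(\w)(\mf q)=0$.

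A \emph{type} is a tuple $(r_1,\dots,r_s)$ of non-negative integers with sum $r\leq(\log\log H)^2$. A \emph{label} of this type is a sequence $\tau=(\mf q_i,b_i)_{1\leq i\leq r}$ of the following kind. The first $r_1$ primes $\mf q_i$ lie in $\Pi_1$, the next $r_2$ in $\Pi_2$, and so on. They lie above distinct primes $\mf p_i$ of $k$, and $b_i\in\O_k/\mf p_i$. Put
\[
\mf n_\tau=\mf m\mf p_0^2\prod_{N\mf p\leq z}\mf p\ \prod_{i=1}^r\mf p_i^2,\qquad \mc N=\prod_j|\Pi_j|^{r_j}.
\]
For large $H$ the norm of $\mf n_\tau$ is at most $\exp((\log H)^{1/3})$.

Say that $f\in\mc F$ \emph{fits} $\tau$ if there is $b\in\mc B$ with $b\equiv b_i\bmod\mf p_i$ such that $f(b-\alpha)$ has valuation $1$ at each $\mf q_i$, and valuation $0$ at the other primes outside $S$ dividing $\mf n_\tau$. Say that $f$ \emph{realizes} $\tau$ if $b$ can moreover be chosen so that the part of each $f(b-\alpha_P)$ prime to $\mf n_\tau$ is a prime ideal.

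Fitting depends only on $f\bmod\mf n_\tau$. It holds for $O(|\mc F|\prod N\mf p_i^{-1})$ polynomials, because it forces $f(b_i-\alpha)\equiv0\bmod\mf q_i$. By Proposition~\ref{prop:schinzel}, all but a proportion $O(1/z)$ of them realize $\tau$. Summing over the labels of a given type, we get
\begin{equation}\label{eq:upper}
\#\{(f,\tau):\ f\text{ fits but does not realize }\tau\}\ll|\mc F|\,\mc N/z.
\end{equation}

\emph{Step 2: good polynomials.} If $f$ is primitive and $\mf p\notin S$, then $N_{L/k}f(x-\alpha)$ is non-zero modulo $\mf p$, of degree at most $nD<N\mf p$. So $f$ fits the empty label. Call $f$ \emph{good} if it is primitive and irreducible, satisfies the conclusions of Proposition~\ref{prop:class} and Lemma~\ref{lem:cheb}, and realizes the empty label. A positive proportion of $\mc F$ is good.

For good $f$, choose an $\emptyset$-admissible element and form the group $V$ of Section~\ref{S5}. Define
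\[
V_0=V,\qquad V_j=\{\xi\in V_{j-1}:\ \psi_{P_j}(\xi)\in\F_2\psi_{P_j}(\w)\}.
\]
By Lemma~\ref{lem:V} we have $\w\in V_s\subset\mc D(k)$. The numbers $r_j=\dim V_{j-1}/V_j$ form a type, which we call the type of $f$.

\emph{Step 3: a good polynomial fits many useful labels.} Let $\mf Q$ be a prime of $K_{P_j}$ of degree $1$ above a prime of $\Pi_j$, and not above $\Sigma$. Then $\lambda_{\mf Q}$ vanishes on $V_j$, and so defines a linear form on $V_{j-1}/V_j$.

Apply Lemma~\ref{lem:cheb} to the characters in $\psi_{P_j}(V_{j-1})$. By Lemma~\ref{lem:V}(2), the characters $\chi_0$ that occur belong to a finite set independent of $f$, so the prime ideal theorem applies to them. By orthogonality, each linear form on $V_{j-1}/V_j$ arises from
\[
2^{-r_j}|\Pi_j|\bigl(1+O(\exp(-c\sqrt{\log Z}))\bigr)
\]
primes $\mf Q$. Here we used $r_j\leq(\log\log H)^2=o(\sqrt{\log Z})$.

The polynomial $N_{L/k}f(x-\alpha)$ is separable. Indeed, $f$ remains irreducible over the splitting field of $L$, so two of its roots cannot differ by a non-zero element of that field. Discard the $O(\log H)$ primes $\mf Q$ that divide $a_0$ or the discriminant of this polynomial. A remaining prime $\mf Q\mid\mf q\mid\mf p$ corresponds to the pair $(\mf q,b)$, where $b\equiv\theta+\alpha_{P_j}\bmod\mf Q$. This $b$ is a simple root of $N_{L/k}f(x-\alpha)$ modulo $\mf p$, so it has a lift at which the valuation is exactly $1$. Thus any sequence of remaining primes, above distinct primes of $k$, gives a label that $f$ fits.

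A uniformly random square matrix over $\F_2$ is invertible with probability greater than $1/4$. Hence, for large $H$, the polynomial $f$ fits at least $5^{-s}\mc N$ labels of its type with the following property: for each $j$, the $r_j$ forms $\lambda_{\mf Q}$ attached to $P_j$ are a basis of the dual of $V_{j-1}/V_j$. Call these labels \emph{useful}. For a useful label, the $\lambda_{\mf Q}$ are linearly independent on $V$ and their common kernel is $V_s$.

\emph{Step 4: conclusion.} By \eqref{eq:upper}, only $O(|\mc F|/z)$ good polynomials of a given type realize no useful label. There are $O((\log\log H)^{2s})=o(z)$ types. So some good $f$ realizes a useful label. This gives a $T$-admissible element $t'$ to which Proposition~\ref{prop:compare} applies, and $\Sel^2(A_{t'})=\{\xi(t'):\xi\in V_s\}$. The approximation properties hold by the choice of $\mf m$ and $\mc B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t1}]
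The torsor $Y$ is killed by $2$, so $I(X)$ is a power of $2$. It is enough to find a point of odd degree. By corestriction, an adelic point orthogonal to $\Br_{\rm vert}$ remains so over $k'$. We may therefore assume that $k'=k$.

Every fibre of $X$ has a component of multiplicity $1$, so $\Br_{\rm vert}$ is finite modulo constants. Hence we may move the archimedean components of the adelic point above $U$. By Lemma~\ref{lem:D}(1) we are in Situation~\ref{sit2}.

Take $t\in U(K)$ as in Theorem~\ref{thm:selmer}. By Condition (D), the group $\Sha(A_t)[2]$ is generated by $[Y_t]$. The polarization comes from a line bundle, so the Cassels--Tate pairing is alternating \cite{PS99}. It is non-degenerate on the finite group $\Sha(A_t)[2^\infty]$, so $\Sha(A_t)[2]$ has even dimension. Hence $[Y_t]=0$, and $X(K)\neq\emptyset$.
\end{proof}

\section{Proofs of Theorems~\ref{t2} and~\ref{t3}}\label{S7}

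\subsection{Pencils of hyperelliptic curves}\label{S7.1}

Let $\mc C\to\P^1_k$ be a smooth projective surface whose generic fibre is a double cover of $\P^1_{k(t)}$ of genus at least $2$, with Jacobian $A$. Suppose that its Weierstrass sections $W_a$, for $a\in R$, and the points below its singular fibres are defined over a finite Galois extension $\Lambda/k$. Suppose that each singular fibre consists of two smooth, geometrically integral curves meeting transversally in two geometric points.

Put $\widetilde M=\F_2^R/\F_2R$. Then $M=A[2]\subset\widetilde M$ consists of the classes of even subsets of $R$, and the Weil pairing is the parity of the intersection. The extension $\widetilde M$ of $\F_2$ by $M$ has a class $\w\in H^1(k,M)$, whose torsor is $Y=\Pic^1$; see \cite[\S3.1]{CTSS26}.

By \cite[\S9.6]{BLR90} we are in Situation~\ref{sit}. The image of a divisor in the group of components at $P$ is the parity of its degree on one component of $\mc C_P$. So $e_P$ is the set of Weierstrass sections meeting that component. This set is stable under $\Gamma_{L_P}$, so $\phi_P$ extends equivariantly to $\widetilde M$, and $\psi_P(\w)=0$.

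Let $\mc E$ be the graph on $R$ whose edges are the pairs $\{a,b\}$ that occur as $e_P$ for a geometric point $P$. Suppose that $\mc E$ is connected and that each edge comes from a single point. The \emph{cut} of a subset of $R$ is the set of edges leaving it. Cuts embed $\widetilde M$ in $\F_2^{\mc E}$, so $\phi$ is injective. The residues of $\xi\in\mc S(\Lambda)$ define a \emph{pattern} $\e(\xi)\in\F_2^{\mc E}$. For $m\in M$, the pattern of $\delta(m)$ is the cut of $m$.

Finally, suppose given sections $Q_\nu$, each defined over a quadratic field $k(\sqrt{c_\nu})$ and conjugate to its image under the hyperelliptic involution. Suppose that the $c_\nu$ are independent in $\Lambda^\times/\Lambda^{\times2}$. Suppose also that, in the fibre of an edge $\{a,b\}$, no $Q_\nu$ meets the component containing $W_a$ and $W_b$. Fix a Weierstrass section $W$.

\begin{prop}\label{prop:hyper}
Let $G$ be a Sylow $2$-subgroup of $\Gal(\Lambda/k)$. Assume:
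\begin{enumerate}
\item[(a)] every $\xi\in\mc D(\Lambda)$ has the same residues as $\delta(Q)$ for some $Q=m+\sum a_\nu(Q_\nu-W)$, with $m\in M$ and $a_\nu\in\{0,1\}$;
\item[(b)] every $G$-invariant element of $\F_2^{\mc E}/\widetilde M$ lifts to a $G$-invariant element of $\F_2^{\mc E}$.
\end{enumerate}
Then Condition \textup{(D)} holds over $k'=\Lambda^G$. If moreover $\mc C(\mathbf A_k)\neq\emptyset$ and the groups $\Sha(A_t)[2^\infty]$ are finite, then $I(\mc C)=1$.
\end{prop}

\begin{proof}
Let $\xi\in\mc D(k')$, and let $Q$ be as in (a). Let $\Lambda'$ be obtained from $\Lambda$ by adjoining all $\sqrt{c_\nu}$. Over $\Lambda'$, the class $\xi-\delta(Q)$ is a homomorphism $\Gamma_{\Lambda'}\to M$ killed by $\phi$, so it is zero. Hence the $2$-covering defined by $\xi$ has a $\Lambda'(t)$-point $x$ above $Q$.

Let $\sigma\in\Gal(\Lambda'/\Lambda)$ move only $\sqrt{c_\nu}$. Then $2(\sigma x-x)=\sigma Q-Q$, so $\sigma x-x\in-a_\nu(Q_\nu-W)+M$. The images of this point in the groups of components are the values $\psi_P(\xi)(\sigma)=0$. On $\mc E$ they form the cut of a set whose cardinality has the parity of $a_\nu$. Only $\emptyset$ and $R$ have empty cut, so $a_\nu=0$.

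Thus $Q=m$. The cut of $m$ is $G$-invariant, so $m\in M(k')$. The class $\xi-\delta(m)$ lies in $H^1(k',M)$ and dies in $H^1(k',\F_2^{\mc E})$. By (b) it dies in $H^1(k',\widetilde M)$, so it lies in $\F_2\w$. This proves (D).

Choose a finite set $S_0$ of places of $k'$ outside which the description of the fibres of $\mc C$ spreads out and the residue fields are large. By the Weil bounds and Hensel's lemma, every smooth fibre over a finite extension of $k'$ has local points at the places not above $S_0$. Choose local points of $\mc C$ on smooth fibres, map them to $\Pic^1$, and apply Theorem~\ref{thm:selmer} over $k'$. We obtain an everywhere locally soluble curve $\mc C_t$ over an extension $K/k$ of odd degree, such that $\Sha(A_t)[2]$ is generated by the class of $\Pic^1_{\mc C_t}$.

This group has even dimension by \cite[Theorem 8 and Corollary 12]{PS99}, so it is zero. A rational divisor class on an everywhere locally soluble curve contains a rational divisor. Hence $\mc C_t$ has index $1$ over $K$. Since $I(\mc C)$ divides $2$, it equals $1$.
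\end{proof}

\begin{lemma}\label{lem:sylow}
Hypothesis \textup{(b)} holds in each of the following cases:
\begin{enumerate}
\item $\mc E$ is the complete bipartite graph on $I\sqcup J$, neither $|I|$ nor $|J|$ is a power of $2$, and $G$ is a Sylow $2$-subgroup of $S_I\times S_J$;
\item $\mc E$ is the complete graph on $R$, and $G$ is a Sylow $2$-subgroup of $S_R$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\F_2^{\mc E}/\widetilde M=(\F_2^I/\F_2I)\otimes(\F_2^J/\F_2J)$ and $G=G_I\times G_J$. So it is enough to lift the invariants of each factor. The groups $G_I$ and $G_J$ are generated by permutations with a fixed point, and such a permutation cannot send a set to its complement.

(2) We use induction on $|R|$, allowing it to be odd. The case $|R|=2$ is trivial. If $|R|$ is odd, then $G$ fixes a vertex, and we take the unique lift that vanishes on the edges through it.

Otherwise $G=\F_2\wr G'$ preserves a partition of $R$ into at least two blocks $\{a,a'\}$, and $G'$ is a Sylow subgroup of the symmetric group of the blocks. Let $\e$ be a lift. Invariance under the transposition $(aa')$ shows that $\e_{ab}+\e_{a'b}$ is independent of $b\notin\{a,a'\}$. Adding a cut, we make it zero for every block. Lifts normalized in this way differ by cuts of unions of blocks. So their values on the edges inside blocks are $G$-invariant, and they define a $G'$-invariant class on the complete graph of blocks. We lift that class by induction.
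\end{proof}

\subsection{The surfaces $y^2=f_1(x_1)f_2(x_2)$}

\begin{proof}[Proof of Theorem~\ref{t2}]
Let $\Lambda$ be the splitting field of $f_1f_2$. Put $c_0=f_1(0)f_2(0)$, and let $c_\infty$ be the product of the leading coefficients. By Hilbert's irreducibility theorem, we can make fractional linear changes of $x_1$ and $x_2$ so that $c_0$ and $c_\infty$ are independent in $\Lambda^\times/\Lambda^{\times2}$. Let $(\alpha_i)_{i\in I}$ and $(\beta_j)_{j\in J}$ be the roots of $f_1$ and $f_2$. The ratios $t_{ij}=\beta_j/\alpha_i$ are distinct, by the hypothesis on the Galois group.

The pencil $x_2=tx_1$ gives the curves $y^2=f_1(x)f_2(tx)$. Let $\mc C$ be obtained from the double cover of $\P^1\times\P^1$ by blowing up its nodes and the base points of the pencil. Its singular fibres are as follows.
\begin{itemize}
\item At $t_{ij}$ the fibre is a normalized nodal curve together with an exceptional conic. Here $e_P=\{i,j\}$.
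\item At $t=0$ it is the preimage of $\{x_2=0\}\cup\{x_1=\infty\}$, and similarly at $t=\infty$. Here $e_P=I$.
\end{itemize}
The base points give sections $Q_0$ and $Q_\infty$, which meet different components at $t=0$. So we are in the setting of \S\ref{S7.1}, with $\mc E$ complete bipartite. By Lemma~\ref{lem:sylow}, it remains to check (a). The points of $M$ and $Q_0-W$ realize all cuts, and $Q_0-Q_\infty$ changes only the residues at $0$ and $\infty$. It therefore suffices to show that the pattern of every $\xi\in\mc D(\Lambda)$ is a cut.

Write
\[
\xi=\xi_0+\e_0\,(t\otimes I)+\sum_{i,j}\e_{ij}\,\bigl((\alpha_it-\beta_j)\otimes\{i,j\}\bigr),\qquad\xi_0\in H^1(\Lambda,M).
\]
The residue at $\infty$ lies in $\F_2I$. So the row sums of $(\e_{ij})$ are all equal, and so are the column sums. Hence the class of the pattern modulo cuts lies in $M_I\otimes M_J$, where $M_I$ is the even part of $\F_2^I/\F_2I$. The modules $M_I$ and $M_J$ are absolutely simple \cite[\S3.2]{CTSS26}, so their tensor product is a simple $\Gal(\Lambda/k)$-module. The image of $\mc D(\Lambda)$ is a submodule. Suppose that it is everything.

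Number the elements of $I$ and of $J$. Some $\xi$ has pattern $\{3,5\}\times\{1,3\}$ up to a cut. Add to it its conjugate under $(34)\in S_I$. The sum has pattern $\{3,4\}\times\{1,3\}$ up to the cut of an even set, which we remove by adding some $\delta(m)$. The resulting class is unramified at $t_{ij}$ for $i,j\in\{1,2\}$. Multiply the four equations $\psi_{t_{ij}}(\xi)=0$, computed by \eqref{eq:psi}. The contributions of $\xi_0$ and $\e_0$ cancel, and we find that
\[
(\alpha_3-\alpha_1)(\alpha_4-\alpha_1)(\alpha_3-\alpha_2)(\alpha_4-\alpha_2)\in\Lambda^{\times2}.
\]

By conjugation, the product of the differences along any $4$-cycle in $I$ is a square in $\Lambda(\sqrt{-1})$. The cycles $(1,2,3,4)$ and $(1,4,5,3)$ show that the same holds for
\[
u=(\alpha_1-\alpha_2)(\alpha_1-\alpha_3)(\alpha_2-\alpha_3)(\alpha_3-\alpha_4)(\alpha_3-\alpha_5)(\alpha_4-\alpha_5).
\]
By symmetry it holds for the analogous product $u'$ in the $\beta_j$. The transposition $(12)\in S_I$ negates $u$, and $(12)\in S_J$ negates $u'$. Some non-trivial element of the group they generate extends to an involution $\sigma$ of $\Lambda(\sqrt{-1})$ fixing $\sqrt{-1}$. Say $\sigma u=-u$. Then $\sigma\sqrt u=\pm\sqrt{-1}\sqrt u$, so $\sigma^2\sqrt u=-\sqrt u$. This is a contradiction.
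\end{proof}

\subsection{Incomplete norm forms}

\begin{proof}[Proof of Theorem~\ref{t3}]
Let $\Lambda$ be the normal closure of $E$, and let $\ell_a$, for $a\in R$, be the embeddings $E\to\Lambda$, viewed as linear forms on $V$. Some four of them are linearly independent, so any four are, by conjugation. For $v_1,v_2,v_3\in V$, let $[abe]$ be the determinant of the values of $\ell_a,\ell_b,\ell_e$ on these vectors.

Choose $v_2$ and $v_3$ general. Then the curve $y^2=cN_{E/k}(tv_2+v_3)$ is geometrically integral, so it has local points outside a finite set of places. Also, the determinants $[abe]$ are pairwise non-proportional linear forms in $v_1$. By Hilbert's irreducibility theorem with weak approximation \cite{Eke90}, we can choose $v_1$ such that the surface
\[
y^2=cN_{E/k}(xv_1+tv_2+v_3)
\]
has points with $y\neq0$ everywhere locally, and
\begin{equation}\label{eq:indep}
\text{no non-empty product of $[abe]$ over distinct triples lies in $\pm\Lambda^{\times2}$.}
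\end{equation}
It is enough to show that a smooth model of this surface has index $1$.

After a general unimodular change of the basis $v_1,v_2,v_3$, the element $cN_{E/k}(v_1)$ is not a square in $\Lambda$, and the nodes $\ell_a=\ell_b=0$ have distinct finite coordinates $t_{ab}$. Blow up the nodes and the base points of the pencil given by $t$. We are in the setting of \S\ref{S7.1}, with $\mc E$ complete and with one section $Q_\nu$, at $x=\infty$. By Lemma~\ref{lem:sylow}, we need only show that the pattern $\e$ of each $\xi\in\mc D(\Lambda)$ is a cut. Equivalently, all $\Delta_{abe}=\e_{ab}+\e_{ae}+\e_{be}$ vanish.

Let $x_a=u_at+r_a$ be the $x$-coordinate of $W_a$. Then
\[
\xi=\xi_0+\sum\e_{ab}\bigl((x_a-x_b)\otimes\{a,b\}\bigr),\qquad
(x_a-x_e)(t_{ab})=\frac{\pm[abe]}{(u_a-u_b)\,\ell_a\ell_b\ell_e(v_1)}.
\]
Since $\xi$ is unramified at infinity, $\sum_e\e_{ae}$ is independent of $a$. So if $\e_{ab}=0$, then \eqref{eq:psi} gives
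\[
\psi_{t_{ab}}(\xi)=\pm\ang{\xi_0,\{a,b\}}\,h_ah_b\prod_{e\neq a,b}[abe]^{\Delta_{abe}}\ \in\ \Lambda^\times/\Lambda^{\times2},
\]
where $h_a=\prod_{e\neq a}\ell_e(v_1)^{\e_{ae}}$.

Call a cycle \emph{even} if the sum of $\e$ over its edges is $0$. Take an even cycle avoiding a vertex $e$. On this cycle $\e$ agrees with the cut of some set, which we can make even by adjoining $e$. Adding some $\delta(m)$ to $\xi$ does not change $\Delta$, so we may assume that $\e$ vanishes on the cycle. Multiply the equations $\psi_{t_{ab}}(\xi)=0$ along it. The terms $\xi_0$ and $h_a$ cancel, and \eqref{eq:indep} gives $\Delta_{abe}=0$ for every edge $\{a,b\}$ of the cycle.

Suppose now that $\Delta_{abe}=1$. Then no triangle $a,b,e'$ is even, so $\Delta_{abe'}=1$ for all $e'$. Repeating this, we find that $\Delta$ is identically $1$. But then every $4$-cycle is even, which forces $\Delta_{abe}=0$. This contradiction completes the proof.
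\end{proof}

\end{document}
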